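\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propo}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\lt}{\mathscr{L}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Sixth moments and density of resonances]{Sixth moments and the density of resonances for convex co-compact hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a convex co-compact hyperbolic surface whose limit set has dimension $\delta$. We prove that for $\sigma>\delta/2$ it has $O(1+T^{1+\delta-6(\sigma-\delta/2)+\e})$ resonances with $\Re(s)\geq\sigma$ and $|\Im(s)|\leq T$. The best coefficient previously known in place of $6$ was $4$. We also obtain an explicit essential spectral gap for $\frac14<\delta<\frac7{12}$, of size $\frac1{14}$ when $\delta=\frac12$. Both results come from a sharp estimate for nearly collinear triples of points in the plane.
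\end{abstract}

\maketitle

\section{Introduction and results}

On a hyperbolic surface of infinite area, the decay of waves and the error terms in orbit counting are governed by the resonances of the Laplacian. This paper is concerned with the number of resonances that have a large real part. Let $X=\Gamma\backslash\mathbb H^2$ be a non-elementary convex co-compact surface of infinite area, and let $\delta\in(0,1)$ be the Hausdorff dimension of the limit set of $\Gamma$. The resolvent $(\Delta_X-s(1-s))^{-1}:C_0^\infty(X)\to C^\infty(X)$ extends meromorphically to $\mathbb C$, and its poles form the set $\mathcal R_X$ of resonances. They all satisfy $\Re(s)\leq\delta$, and all but finitely many satisfy $\Re(s)\leq\frac12$; see \cite{Bor}. Counting with multiplicity, put
$$N(\sigma,T):=\#\{s\in\mathcal R_X:\ \Re(s)\geq\sigma,\ 0\leq\Im(s)\leq T\}.$$

The fractal Weyl bound of Zworski and Guillop\'e--Lin--Zworski \cite{Zw,GLZ} is $N(\sigma,T)=O(T^{1+\delta})$. Jakobson and Naud \cite{JN} conjectured that $N(\sigma,T)$ stays bounded when $\sigma>\delta/2$, and Naud \cite{Na} proved that in this range the exponent $1+\delta$ can be lowered. The later quantitative results take the form
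\begin{equation}\label{shape}
N(\sigma,T)=O\big(1+T^{1+\delta-c(\sigma-\delta/2)+\e}\big).
\end{equation}
Dyatlov \cite{Dy} obtained $c=2$, through a bound valid in each window of unit height, and Soares \cite{So1} obtained $c=4$. Cunningham \cite{Cu} and Soares \cite{So2} have since improved the bound in unit windows for $\sigma$ near $\delta$. Our main result is the following.

\begin{thm}\label{main}
Let $X$ be as above. For every $\sigma>\delta/2$ and $\e>0$, as $T\to+\infty$,
$$N(\sigma,T)=O\big(1+T^{1+\delta-6(\sigma-\delta/2)+\e}\big).$$
\end{thm}

In particular, if $\sigma>2\delta/3$, the box $[\sigma,\delta]+i[k,k+1]$ is free of resonances for all integers $k$ outside a set of density zero. This was known for $\sigma>3\delta/4$ \cite{So1}. The analogue of the density hypothesis for the Riemann zeta function is \eqref{shape} with $c=2+2/\delta$, for which the exponent decreases linearly from $1+\delta$ at $\sigma=\delta/2$ to $0$ at $\sigma=\delta$. Theorem \ref{main} proves this for $\delta\geq\frac12$, and is stronger than it for $\delta>\frac12$.

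The same method gives a bound at every height. Set
$$\sigma_*:=\max\Big\{\frac{6\delta}7,\ \frac{10\delta+1}{14}\Big\}.$$

\begin{thm}\label{gap}
For every $\sigma>\delta/2$ and $\e>0$, the box $[\sigma,\delta]+i[T,T+1]$ contains $O(T^{\frac72(\sigma_*-\sigma)+\e})$ resonances. In particular $N(\sigma,T)=O(1)$ for $\sigma>\sigma_*$.
\end{thm}

One has $\sigma_*<\min\{\delta,\frac12\}$ exactly when $\frac14<\delta<\frac7{12}$, and for $\delta=\frac12$ the essential gap is $\frac12-\sigma_*=\frac1{14}$. Some gap below $\min\{\delta,\frac12\}$ always exists, by \cite{Na0,BD1,BD2}. Recently Cohen and Dyatlov \cite{CD} found an explicit one for $\delta$ near $\frac12$. At $\delta=\frac12$ its size is $\frac1{64}$, raised to $\frac1{40}$ in a revised version. Their argument applies to general Ahlfors regular sets, whereas the proof of Theorem \ref{gap} uses the group.

We do not prove the Jakobson--Naud conjecture, nor the density hypothesis for $\delta<\frac12$. In the formulation used below, \eqref{shape} follows from an optimal bound for the $c$-th Schatten norm of the matrix $(|x-y|^{-2it})$, averaged over $t$, where $x$ and $y$ run through a discretization of the limit set. The conjecture would follow from such bounds for all $c$. The value $c=6$ is accessible because the phase of the sixth moment vanishes exactly when three points of the plane are collinear. This is the classical condition for three pairs of points to be in involution. A finite set $A\times A$ has $O((\#A)^4\log\#A)$ collinear triples by the Szemer\'edi--Trotter theorem (see \cite{ER}), and Theorem \ref{triples} is a counterpart of this for measures.

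Several ingredients are borrowed. Averaging a determinant over $\Im(s)$ is the idea of \cite{Na}, developed in \cite{So1}. The transfer operator of \S2 is that of Dyatlov--Zworski \cite{DZ}, and the matrix above is the operator in the fractal uncertainty principle of Dyatlov--Zahl \cite{DZa}. The one deep input is the two-ends Furstenberg estimate of Wang--Wu \cite{WW}, which rests on \cite{OS,RW,DW}. Its consequence in \S5 is a weighted form of a theorem of Demeter--O'Regan \cite[Theorem 1.5]{DO}. Such estimates were applied to $L^6$ norms of Fourier transforms of curved measures in \cite{DW,DO,OWY}, and to spectral gaps, through a fourth moment, in \cite{CD}. The factorization in \S7 is a form of the induction on scales of \cite{DJ}, and weighing operator norms against the rarity of bad words is in the spirit of \cite{An}.

Sections 2 and 3 reduce the zeta function to a matrix. In \S4 we state two estimates for this matrix and deduce the theorems from them. Section 5 contains a lower bound for families of tubes. It is used in \S6 to prove the first estimate, from which the second is derived in \S7.

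We write $A\lesssim B$ for $A\leq CB$. We write $A\lessapprox B$ if $A\leq C_\e h^{-\e}B$ for every $\e>0$, where $h$ is the smallest scale under discussion. For an operator, $\|\cdot\|_q$ is the Schatten norm \cite{Si} and $\|\cdot\|$ is the operator norm. For a measure, $\|\nu\|$ is the total mass.

\section{Transfer operator and a multiple of the zeta function}

The standard facts recalled in this section can be found in \cite[Chapters 14, 15]{Bor}. We may take $\Gamma$ to be a Schottky group. Thus there are open discs $\D_1,\dots,\D_{2m}$ centered on $\R$, with disjoint closures, and generators $\gamma_j$ mapping $\D_j$ onto the exterior of $\overline{\D_{j+m}}$, with $\gamma_{j+m}=\gamma_j^{-1}$ (indices mod $2m$). Let $I_j=\overline{\D_j}\cap\R$. We identify elements of $\Gamma$ with reduced words.

For $\alpha=\gamma_{j_1}\cdots\gamma_{j_n}\neq1$, with lower left matrix entry $c$, set
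$$\alpha^+=\alpha(\infty)\in I_{j_1+m},\qquad\alpha^-=\alpha^{-1}(\infty)\in I_{j_n},\qquad\ell_\alpha=c^{-2}.$$
Then $\ell_\alpha$ tends to $0$ exponentially with $n$. Write $\alpha\to\beta$ if the word $\alpha\beta$ is reduced. This means that $\alpha^-$ and $\beta^+$ lie in different discs. Direct computation gives
\begin{equation}\label{mob}
\alpha(z)=\alpha^+-\frac{\ell_\alpha}{z-\alpha^-},\qquad\alpha'(z)=\frac{\ell_\alpha}{(z-\alpha^-)^2},\qquad\ell_{\alpha\beta}=\frac{\ell_\alpha\ell_\beta}{(\beta^+-\alpha^-)^2}.
\end{equation}
Hence, if $\alpha\to\beta$,
\begin{equation}\label{quasi}
\ell_{\alpha\beta}\asymp\ell_\alpha\ell_\beta,\qquad(\alpha\beta)^+=\alpha^++O(\ell_\alpha),\qquad(\alpha\beta)^-=\beta^-+O(\ell_\beta).
\end{equation}

Call a finite family of real numbers \emph{$h$-regular} if each interval of length $r\geq h$ contains $O((r/h)^\delta)$ of its members.

\begin{lem}\label{count}
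Fix $C_0$. As $\alpha$ runs over the words with $h/C_0\leq\ell_\alpha\leq C_0h$, both families $(\alpha^+)$ and $(\alpha^-)$ are $h$-regular.
\end{lem}

\begin{proof}
The Patterson--Sullivan measure $\mu$ is $\delta$-conformal, charges each $I_j$, and satisfies $\mu(I)\lesssim|I|^\delta$ for all intervals $I$. Let $J_\alpha$ be the image under $\alpha$ of the union of the $I_j$ not containing $\alpha^-$. It lies within $O(h)$ of $\alpha^+$, and $\mu(J_\alpha)\asymp h^\delta$. Two such sets meet only if the two words are of the form $\alpha$ and $\alpha\beta$, and then $\ell_\beta\asymp1$, which leaves $O(1)$ choices for $\beta$. So the $J_\alpha$ have bounded overlap, and the claim for $\alpha^+$ follows by comparing measures. For $\alpha^-$, pass to inverses.
\end{proof}

Let $\D^\alpha$ be the union of the discs not containing $\alpha^-$, and let $H^2$ denote Bergman spaces. On $H^2(\bigcup\D_j)$ define
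$$\lt_{s,\alpha}f=\one_{\D^\alpha}\,(\alpha')^s\,f\circ\alpha,\qquad\lt_{s,1}=I,\qquad\lt_s=\sum_j\lt_{s,\gamma_j},$$
using the logarithm of $\alpha'$ that is real on $\R$. The Selberg zeta function equals $\det(I-\lt_s)$. Its zeros in $\Re(s)>0$ are the resonances there, with multiplicity \cite{PP}.

Let $h$ be small. Let $\mathcal P$ be the finite set of words, including $1$, all of whose non-empty suffixes $\beta$ have $\ell_\beta>h$. Let $\W(h)$ be the set of reduced words $\gamma_j\beta\notin\mathcal P$ with $\beta\in\mathcal P$. Then $\ell_\alpha\asymp h$ on $\W(h)$, and every word with $\ell_\alpha\leq h$ has a suffix in $\W(h)$. The product $\lt_{s,\beta}\lt_{s,\alpha}$ equals $\lt_{s,\alpha\beta}$ if $\alpha\to\beta$, and is zero otherwise. Therefore
$$\Big(\sum_{\beta\in\mathcal P}\lt_{s,\beta}\Big)(I-\lt_s)=I-\sum_{\alpha\in\W(h)}\lt_{s,\alpha}.$$
The last sum is the trace class map $f\mapsto(f\circ\alpha)_\alpha$, with values in $\bigoplus_{\alpha\in\W(h)}H^2(\D^\alpha)$, followed by the map $(f_\alpha)\mapsto\sum\one_{\D^\alpha}(\alpha')^sf_\alpha$. Composing them in the other order gives the operator
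$$(\M_sf)_\beta(z)=\sum_{\alpha\to\beta}\alpha'(\beta z)^sf_\alpha(\beta z),\qquad\alpha,\beta\in\W(h),$$
which has the same Fredholm determinant. Consequently
$$Z_h(s):=\det(I-\M_s^6)$$
is the product of the Selberg zeta function and an entire function.

\section{Pointwise reduction to a matrix}

We begin with a familiar remark on Schur multipliers.

\begin{lem}\label{schur}
Let $k(\xi,\eta)$ be the kernel of an operator between $L^2$ spaces. Let $v(\eta)$ take values in a fixed compact set $V\subset\R^d$, and let $(g_\xi)$ be bounded in $C^{d+1}$ on a fixed neighborhood of $V$. Multiplying $k$ by $g_\xi(v(\eta))$ increases each norm $\|\cdot\|_q$, $1\leq q\leq\infty$, by at most a constant factor.
\end{lem}

\begin{proof}
Cut off $g_\xi$ and expand it in a Fourier series, with coefficients $c_n(\xi)$. Then $\sum_n\sup|c_n|=O(1)$, and each term composes the operator with two multiplication operators.
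\end{proof}

We call $g_\xi(v(\eta))$ a \emph{smooth factor}. Since the $I_j$ are disjoint, a smooth factor may be defined separately on each of them. Now set
$$B_t:=h^\delta\big(\one_{\alpha\to\beta}\,|\beta^+-\alpha^-|^{-2it}\big)_{\beta,\alpha\in\W(h)}.$$
Lemma \ref{count} gives $\|B_t\|_2\lesssim1$.

\begin{propo}\label{reduce}
If $s=\sigma+it$ with $|\sigma|\lesssim1$ and $|t|\lesssim h^{-1}$, then $\|\M_s\|_q\lesssim h^{\sigma-\delta}\|B_t\|_q$ for $q\geq1$.
\end{propo}

\begin{proof}
Let $(e_{j,k})_{k\geq0}$ be the orthonormal basis of centered monomials of $H^2(\D_j)$. Let $\mathcal C_i$ be a fixed circle slightly larger than $\partial\D_i$. If $\D_i\subset\D^\beta$ and $w$ is on or inside $\mathcal C_i$, then $\beta w=\beta^++O(h)$. This point stays in a fixed compact subset of the disc $\D_j$ containing $\beta^+$, so $|e_{j,k}(\beta w)|\lesssim\theta^k$ for some $\theta<1$.

Split $\M_s$ into pieces indexed by $(i,j,k)$: the input is a multiple of $e_{j,k}$ in each slot $\alpha$, and the output is restricted to $\D_i$ in each slot $\beta$ with $\beta^+\in\D_j$ and $\D_i\subset\D^\beta$. By Cauchy's formula this piece is
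$$\frac1{2\pi i}\oint_{\mathcal C_i}\big(\alpha'(\beta w)^se_{j,k}(\beta w)\big)_{\beta,\alpha}\otimes\frac{dw}{w-z}.$$
By \eqref{mob},
$$\alpha'(\beta w)^s=\ell_\alpha^s\,|\beta^+-\alpha^-|^{-2it}\cdot|\beta^+-\alpha^-|^{-2\sigma}\Big(1+\frac{\beta w-\beta^+}{\beta^+-\alpha^-}\Big)^{-2s}.$$
As $|s||\beta w-\beta^+|\lesssim1$, the last two terms form a smooth factor in the variable $\alpha^-$. The piece therefore has norm $O(\theta^kh^{\sigma-\delta}\|B_t\|_q)$, and we sum over $(i,j,k)$.
\end{proof}

\section{Applying Jensen's formula}

The two estimates we need are the following. The first is the heart of the paper.

\begin{propo}\label{sixth}
Let $I,J$ be compact intervals. Let $\Phi(x,y)=xy$, or let $\Phi(x,y)=\log|x-y|$ with $I\cap J=\emptyset$. If $(x_i)\subset I$ and $(y_j)\subset J$ are $h$-regular, then for $1\leq T\lesssim h^{-1}$ and $\e>0$,
$$\int_{T\leq|t|\leq2T}\big\|h^\delta\big(e^{it\Phi(x_i,y_j)}\big)_{i,j}\big\|_6^6\,dt\leq C_\e T^{1-2\delta+\e}.$$
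The constant depends only on $\e,\delta,I,J$ and the constants implicit in the hypotheses.
\end{propo}

\begin{propo}\label{fixed}
For $t\asymp h^{-1}$ we have $\|B_t\|_{7/2}\lessapprox h^{\delta-\sigma_*}$.
\end{propo}

They are proved in \S6 and \S7. We first show that they imply the theorems.

\begin{proof}[Proof of Theorems \ref{main} and \ref{gap}]
Take $h=1/T$ and $2\leq q\leq6$, and let $\lambda_j$ be the eigenvalues of $\M_s$. Weyl's inequality gives
$$\log|Z_h(s)|\leq\sum\log(1+|\lambda_j|^6)\lesssim\sum|\lambda_j|^q\leq\|\M_s\|_q^q.$$
If $\Re(s)=2$ and $|\Im(s)|\lesssim T$, then $\|\M_s\|\lesssim h^{2-\delta}$ by Proposition \ref{reduce}. So at these points $-\log|Z_h(s)|\lesssim\|\M_s\|_q^q$ as well.

Let $t\asymp T$, and apply Jensen's formula in the disc with center $2+it$ and radius $R=2-\sigma+\e$. For some $c=c(\e)>0$, the box $[\sigma,\delta]+i[t-c,t+c]$ lies in the concentric disc of radius $R-\e/2$. By Proposition \ref{reduce}, the number of resonances in this box is
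\begin{equation}\label{jensen}
\lesssim T^{q(\delta-\sigma+\e)}\Big(\|B_t\|_q^q+\int_0^{2\pi}\|B_{t+R\sin\theta}\|_q^q\,d\theta\Big).
\end{equation}
With $q=7/2$, Proposition \ref{fixed} gives Theorem \ref{gap}.

For Theorem \ref{main}, split $B_t$ into blocks according to the discs containing $\beta^+$ and $\alpha^-$. Proposition \ref{sixth} applies to each non-zero block, by Lemma \ref{count}. Integrating \eqref{jensen} with $q=6$ over $t\in[T,2T]$, we find that there are $O(T^{1+4\delta-6\sigma+7\e})$ resonances in $[\sigma,\delta]+i[T,2T]$. It remains to sum over dyadic heights.
\end{proof}

\section{A lower bound for the number of tubes}

All scales in this section are dyadic and at most $1$. We put $\kappa=\min\{2\delta,2-2\delta\}$. The following is \cite[Theorem 1.5]{WW} for families of lines of dimension $2\delta$.

\begin{thm}[Wang--Wu]\label{ww}
Let $0<\e_2<\e_1<1$. Consider an $r$-separated set of lines in $\R^2$ such that each ball of radius $R\in[r,1]$ in the space of lines contains $O((R/r)^{2\delta})$ of them. For each line $l$, let $Y(l)$ be a union of $r$-balls contained in the unit disc and in the $r$-neighborhood of $l$. Assume that
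\begin{itemize}
\item $|Y(l)|\geq\lambda r$;
\item $|Y(l)\cap B|\leq Lr^2(R/r)^\kappa$ for every ball $B$ of radius $R\in[r,1]$;
\item $|Y(l)\cap J|\lesssim r^{\e_2}|Y(l)|$ for every $r\times r^{\e_1}$ rectangle $J$ along $l$.
\end{itemize}
Then for every $\e>0$, with an implied constant independent of $r,\lambda,L$,
$$\Big|\bigcup_lY(l)\Big|\gtrsim r^{\e+\delta\e_1}\,\lambda^{1/2}\,r^{\delta-1/2}\,L^{-1/2}\sum_l|Y(l)|.$$
\end{thm}

A measure $\nu$ on $[-1,1]^2$ is \emph{admissible} if $\nu(K)\leq|K|^\delta$ for every convex set $K$. If an affine map multiplies areas by $J$ and keeps $\nu$ inside the square, then $J^\delta$ times the image of $\nu$ is again admissible.

Let $\A_r=r\Z\cap[-1,1)$ and $\pi_a(x,y)=y-ax$. An \emph{$r$-tube} of slope $a$ is a strip $\{b\leq\pi_a<b+r\}$ with $a\in\A_r$ and $b\in r\Z$. We write $\tau(p,a)$ for the one containing the point $p$. For $L\geq1$, a set $\Theta\subset\A_r$ is \emph{$L$-sparse} if $\#(\Theta\cap\omega)\leq L(|\omega|/r)^\kappa$ for all dyadic intervals $\omega$ with $r\leq|\omega|\leq1$. Sets that depend on $p$ are assumed to do so measurably.

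\begin{lem}\label{greedy}
Let $D$ be a finite set of dyadic $r$-cubes in $\R^d$, and let $\varkappa>0$. There are a subset $D'\subset D$ and a cover $\mathcal C$ of $D$ by disjoint dyadic cubes, with sides in $[r,1]$, such that each dyadic cube of side $R\in[r,1]$ contains at most $2(R/r)^\varkappa$ members of $D'$, and at least $(R/r)^\varkappa$ if it belongs to $\mathcal C$.
\end{lem}

\begin{proof}
Take $D'$ maximal subject to having at most $\lceil(R/r)^\varkappa\rceil$ members in each dyadic cube of side $R\in[r,1]$. Let $\mathcal C$ consist of the maximal cubes for which equality holds.
\end{proof}

\begin{propo}\label{key}
Let $\nu$ be admissible, and let $\Theta(p)\subset\A_r$ be $L$-sparse for each $p$. If a set $\T$ of $r$-tubes contains $\tau(p,a)$ whenever $a\in\Theta(p)$, then
$$\int(\#\Theta(p))^{3/2}\,d\nu(p)\lessapprox L^{1/2}r^\delta\,\#\T.$$
\end{propo}

\begin{proof}
Let $C(r)<\infty$ be the best constant in this inequality. Fix a small $\e_1$, put $\e_2=\e_1^2$, and take $\rho\asymp r^{\e_1}$ dyadic. Call $p$ \emph{narrow} if some dyadic interval $\omega(p)$ of length $\rho$ contains at least $r^{\e_2}\#\Theta(p)$ elements of $\Theta(p)$.

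Let $E$ be the set of points that are not narrow and have $k\leq\#\Theta(p)<2k$. Apply Lemma \ref{greedy} with $\varkappa=2\delta$ to the $r$-squares meeting $E$. Admissibility, applied to the members of $\mathcal C$, gives $\nu(E)\leq r^{2\delta}\#D'$. Choose a point $p\in E$ in each square of $D'$. Consider the dual line $\{(a,\pi_a(p)):a\in\R\}$, with the $r$-balls centered at its points having $a\in\Theta(p)$. All these balls together cover an area $O(r^2\#\T)$. We keep a fixed proportion of the lines, to make them separated, and shrink the picture by a constant. Theorem \ref{ww} then applies with $\lambda\asymp kr$, and gives
$$\#\T\gtrsim r^{2\e_1}L^{-1/2}r^\delta k^{3/2}\,\#D'\geq r^{2\e_1}L^{-1/2}r^{-\delta}k^{3/2}\nu(E).$$
Summing over dyadic $k$, the points that are not narrow contribute $O(r^{-3\e_1})$ to $C(r)$.

For a narrow point, replace $\Theta(p)$ by $\Theta(p)\cap\omega(p)$. This costs a factor $r^{-3\e_2/2}$. Group these points according to $\omega(p)=[a_0,a_0+\rho)$ and to the $\rho$-tube $\{b_0\leq\pi_{a_0}<b_0+\rho\}$ containing $p$. On one group, the map $(x,y)\mapsto(x,(y-a_0x-b_0)/\rho)$ turns the relevant $r$-tubes into $(r/\rho)$-tubes and preserves $L$-sparseness. Also $\rho^{-\delta}$ times the image measure is admissible. The group thus contributes at most $\rho^\delta C(r/\rho)L^{1/2}(r/\rho)^\delta$ times the number of tubes it uses. Each tube is used by $O(1)$ groups, so
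$$C(r)\lesssim r^{-3\e_1}+r^{-3\e_2/2}\,C(r/\rho).$$
Since $r^{-3\e_2/2}\rho^{3\e_1}\to0$ as $r\to0$, induction gives $C(r)\lesssim r^{-3\e_1}$.
\end{proof}

\begin{cor}
In the same situation, for an $r$-tube $\tau$ of slope $a$ put $w(\tau)=\nu\{p\in\tau:a\in\Theta(p)\}$. Then
\begin{align}
\int\#\Theta(p)\,d\nu(p)&\lessapprox(Lr^{2\delta}\|\nu\|)^{1/3}(\#\T)^{2/3},\label{inc}\\
\sum_\tau w(\tau)^3&\lessapprox Lr^{2\delta}\|\nu\|.\label{cube}
\end{align}
\end{cor}

\begin{proof}
The first bound follows from H\"older's inequality. Apply it to $\T_M=\{\tau:M\leq w(\tau)<2M\}$, keeping in $\Theta(p)$ only the slopes with $\tau(p,a)\in\T_M$. The left side is then at least $M\#\T_M$, so $M^3\#\T_M\lessapprox Lr^{2\delta}\|\nu\|$. Sum over dyadic $M$ between $r^2\|\nu\|$ and $\|\nu\|$. The remaining tubes are negligible, since only $O(r^{-2})$ tubes meet the square.
\end{proof}

\section{Sixth moment estimates}

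Put $\Delta(p_1,p_2,p_3)=\det(p_2-p_1,p_3-p_1)$. Let $\mathcal S_0$ be the class of functions $\psi$ on $\R$ with $\widehat\psi\in C_0^\infty(\R\setminus\{0\})$. Proposition \ref{sixth} will be deduced from the following result.

\begin{thm}\label{triples}
Let $0<\delta<1$ and $\psi\in\mathcal S_0$. Let $W$ be a smooth real function of $(p_1,p_2,p_3)$ with no zeros. Uniformly over admissible measures $\nu$,
$$\Big|\int\psi\big(W\Delta/h\big)\,d\nu(p_1)\,d\nu(p_2)\,d\nu(p_3)\Big|\lessapprox h^{2\delta}.$$
\end{thm}

\begin{proof}[Proof of Proposition \ref{sixth}]
We may assume that $h$ is small. Spread a mass $h^\delta$ uniformly over each interval $[x_i,x_i+h]$, and likewise over each $[y_j,y_j+h]$. This gives measures $\mu_1,\mu_2$ that assign mass $O(r^\delta)$ to every interval of length $r>0$.

Our matrix has the same singular values as the kernel $e^{it\Phi(x_i,y_j)}$ in the variables $(i,u)$ and $(j,v)$, where $u,v\in[0,1]$ carry the measures $h^\delta du$ and $h^\delta dv$. Since $|t|h\lesssim1$, this kernel is $e^{it\Phi(x_i+hu,y_j+hv)}$ times a smooth factor in $(y_j,v)$. So it suffices to treat the operator $K_t:L^2(\mu_2)\to L^2(\mu_1)$ with kernel $e^{it\Phi}$.

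Take $0\leq\varphi\in C_0^\infty(\R\setminus\{0\})$ with $\varphi\geq1$ on $\{1\leq|t|\leq2\}$, and let $\psi(u)=\int\varphi(t)e^{itu}dt$. Expanding $\operatorname{Tr}(K_tK_t^*)^3$, with $x_i,y_i$ now denoting variables of integration, we get
$$\int\varphi(t/T)\|K_t\|_6^6\,dt=T\int\psi(T\Psi)\prod_{i\in\Z/3\Z}d\mu_1(x_i)\,d\mu_2(y_i),$$
where $\Psi=\sum_i\big(\Phi(x_i,y_{i-1})-\Phi(x_i,y_{i+1})\big)$.

If $\Phi=xy$, then $\Psi=-\Delta$ at the points $p_i=\Pi(x_i,y_i)$, where $\Pi$ is the identity. If $\Phi=\log|x-y|$, then $\Psi=\log(P_-/P_+)$, where the products $P_\pm=\prod_i(x_i-y_{i\pm1})$ have the same sign. Multiplying out, we find
$$P_--P_+=\sum_ix_iy_i\,(x_{i+1}+y_{i+1}-x_{i-1}-y_{i-1})=-\Delta(p_1,p_2,p_3),$$
where now $p_i=\Pi(x_i,y_i)$ with $\Pi(x,y)=(x+y,xy)$. This map is a diffeomorphism near $I\times J$. Thus $\Psi=W\Delta$, where $W=-\int_0^1(\theta P_-+(1-\theta)P_+)^{-1}d\theta$ is smooth and has constant sign. We extend $W$ to a smooth function without zeros.

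It remains to check that $\nu=\Pi_*(\mu_1\times\mu_2)$ satisfies $\nu(K)\lesssim|K|^\delta$, so that it is admissible after a fixed normalization. Every convex set lies in a rectangle of comparable area, so let $K$ be a rectangle with sides $u\geq v$. Its preimage has diameter $O(u)$ and lies in a set $\{|G-c|\leq v\}$, where $G=(c_1,c_2)\cdot\Pi$ and $c_1^2+c_2^2=1$. We claim that one of $\partial_xG$, $\partial_yG$ is bounded away from zero on all of $I\times J$. This is clear in the first case. In the second, these derivatives are $c_1+c_2y$ and $c_1+c_2x$, and the claim holds because $I$ and $J$ are separated. So all horizontal sections of the preimage, or all vertical ones, lie in intervals of length $O(v)$. Fubini's theorem gives $\nu(K)\lesssim u^\delta v^\delta$. Now apply Theorem \ref{triples} with $1/T$ in place of $h$.
\end{proof}

To prove Theorem \ref{triples} we must remove the sparseness assumption of \S5. The way to do this depends on $\delta$. Below, $\nu$ is admissible, $h$ is dyadic, and $a(p,p')$ is the slope of the line through $p$ and $p'$.

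\subsection*{The case $\delta\leq\frac12$}
Let $A_1,A_2$ be Borel sets such that $|x-x'|\gtrsim1$ and $|a(p,p')|\leq\frac12$ for all $p=(x,y)\in A_1$ and $p'=(x',y')\in A_2$. For $p$ in one of the two sets, let $m_p(\omega)$ be the $\nu$-measure of the points $p'$ in the other set with $a(p,p')\in\omega$. Summing over dyadic intervals, put
$$\mathcal E(r)=\int_{A_1\cup A_2}\sum_{|\omega|=r}m_p(\omega)^2\,d\nu(p).$$

\begin{propo}\label{low}
If $\delta\leq\frac12$, then $\mathcal E(h)\lessapprox h^{2\delta}\|\nu\|$.
\end{propo}

\begin{proof}
Let $H$ be the maximum of $r^{-2\delta}\mathcal E(r)$ over dyadic $r\in[h,1]$, and fix $r$ attaining it. For an $r$-tube $\tau=\{b\leq\pi_a<b+r\}$, let $\tau^*=\{|\pi_a-b|\leq3r\}$ and $\nu_i(\tau)=\nu(A_i\cap\tau^*)$. If $p\in\tau$ and $a(p,p')\in[a,a+r)$, then $p'\in\tau^*$. Hence
$$Hr^{2\delta}\leq\sum_\tau\nu_1(\tau)\nu_2(\tau)\big(\nu_1(\tau)+\nu_2(\tau)\big).$$
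The tubes with $\min_i\nu_i(\tau)\leq r^3\|\nu\|$ contribute $O(r\|\nu\|)$, and $r\leq r^{2\delta}$. Put $l=\log(2/h)$. Unless $H\lesssim\|\nu\|$, pigeonholing gives a non-empty family $\T$ on which $M_i\leq\nu_i(\tau)<2M_i$, where by symmetry $M_1\leq M_2$, such that
\begin{equation}\label{pig}
Hr^{2\delta}\lesssim l^2M_1M_2^2\,\#\T.
\end{equation}

For $p\in A_2$, let $D(p)$ be the set of slopes of the tubes $\tau\in\T$ with $p\in\tau^*$. Then $\int_{A_2}\#D(p)\,d\nu\gtrsim M_2\#\T$. If $a\in D(p)$, then $m_p([a-Cr,a+Cr])\geq M_1$. So if $|\omega|=R\geq r$, the $Cr$-neighborhood of $\omega$ has $m_p$-mass $\gtrsim M_1\#(D(p)\cap\omega)$. It follows that
\begin{equation}\label{bush}
M_1^2\int_{A_2}\sum_{|\omega|=R}\big(\#(D(p)\cap\omega)\big)^2\,d\nu\lesssim\mathcal E(R)\leq HR^{2\delta}.
\end{equation}

Let $L=C_1l^3M_2/M_1$, with $C_1$ large. Remove from $D(p)$ every dyadic interval $\omega$ with $r\leq|\omega|\leq1$ and $\#(D(p)\cap\omega)>L(|\omega|/r)^{2\delta}$. What is left is an $L$-sparse set $\Theta(p)$. By \eqref{bush} and \eqref{pig},
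$$\int_{A_2}\#(D(p)\setminus\Theta(p))\,d\nu\lesssim\frac{l\,Hr^{2\delta}}{LM_1^2}\lesssim\frac{M_2\#\T}{C_1}.$$
So $\int_{A_2}\#\Theta(p)\,d\nu\gtrsim M_2\#\T$ if $C_1$ is large enough. The tubes $\tau(p,a)$ with $a\in\Theta(p)$ number $O(\#\T)$ in all, and \eqref{inc} gives $M_2^3\#\T\lessapprox Lr^{2\delta}\|\nu\|$. This says that $M_1M_2^2\#\T\lessapprox r^{2\delta}\|\nu\|$. By \eqref{pig}, $H\lessapprox\|\nu\|$.
\end{proof}

\subsection*{The case $\delta>\frac12$}
Here the measure of nearly collinear triples is too large, and we must use the oscillation of $\psi$. For a Schwartz function $\phi$ and a function $f$ with $|f|\leq1$, set
$$X_h^\phi f(a,b)=\frac1h\int\phi\Big(\frac{b-\pi_a(p)}h\Big)f(p)\,d\nu(p).$$
In the next two statements $\phi\in\mathcal S_0$. The constants depend on $\phi$ only through a compact subset of $\R\setminus\{0\}$ supporting $\widehat\phi$, and polynomially through finitely many derivatives of $\widehat\phi$.

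\begin{lem}\label{core}
Let $\delta>\frac12$, and let $r\in[h,1]$ be dyadic. If $E\subset[-1,1)\times[-4,4)$ is a union of $n$ dyadic $r$-squares, then
$$\int_E|X_h^\phi f|^2\lessapprox h^{2\delta-1}\,r^{1-2\delta/3}\,n^{1/3}\,\|\nu\|^{2/3}.$$
\end{lem}

\begin{proof}
Fix $\e>0$. Let $D(p)$ be the set of $a\in\A_r$ for which some $(a',b)\in E$ has $a'\in[a,a+r)$ and $|b-\pi_{a'}(p)|\leq h^{1-\e}$. The tubes $\tau(p,a)$ with $a\in D(p)$ number $O(h^{-\e}n)$ in all. Apply Lemma \ref{greedy}, with $\varkappa=\kappa=2-2\delta$, to the intervals $[a,a+r)$, $a\in D(p)$. We obtain a $2$-sparse set $D'(p)\subset D(p)$ and a cover $\mathcal C(p)$.

For dyadic $R\in[r,1]$, let $\Theta_R(p)\subset\A_R$ be the set of left endpoints of the members of $\mathcal C(p)$ of length $R$. Each such member contains at least $(R/r)^\kappa$ elements of $D'(p)$. So $\Theta_R(p)$ is $2$-sparse at scale $R$, and \eqref{inc} applied to $D'$ gives
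\begin{equation}\label{first}
\int\#\Theta_R(p)\,d\nu\lessapprox h^{-\e}(r/R)^{2-2\delta}\,(r^{2\delta}\|\nu\|)^{1/3}\,n^{2/3}.
\end{equation}

For $a\in\A_R$ put $f_{R,a}(p)=f(p)\one_{a\in\Theta_R(p)}$. Let $(a',b)\in E$, and for each $R$ define $a(R)\in\A_R$ by $a'\in[a(R),a(R)+R)$. Then $f(p)=\sum_Rf_{R,a(R)}(p)$, unless $|b-\pi_{a'}(p)|>h^{1-\e}$. Since $\phi$ decays rapidly, up to an error $O(h^{10}\|\nu\|^2)$ we have
\begin{equation}\label{split}
\int_E|X_h^\phi f|^2\lessapprox\sum_R\sum_{a\in\A_R}\int_a^{a+R}\!\!\int_\R|X_h^\phi f_{R,a}(a',b)|^2\,db\,da'.
\end{equation}

Fix $R$ and put $d=h/R$. Tile the plane by dyadic squares $Q$ of side $d$. For each $a\in\A_R$, cut $Q$ into cells $S$ along the images of the $R$-tubes of slope $a$ under the homothety $[0,1)^2\to Q$. Give these cells the weights $w(S)=\nu\{p\in S:a\in\Theta_R(p)\}$.

The Fourier transform in $b$ of $X_h^\phi f_{R,a}$ is $\widehat\phi(h\eta)\,\widehat{f_{R,a}\nu}(-a'\eta,\eta)$, and $|\eta|\asymp1/h$ on its support. Plancherel's theorem and the substitution $\xi=-a'\eta$ bound the double integral in \eqref{split} by a constant times
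$$h\int_{|\eta|\leq C/h,\ |\xi+a\eta|\leq CR/h}|\widehat{f_{R,a}\nu}(\xi,\eta)|^2\,d\xi\,d\eta.$$
Majorize the indicator of this region by a non-negative function whose Fourier transform is $O(R/h^2)$ and is supported in $\{|x|\leq d,\ |y-ax|\leq h\}$. Translating a cell by this parallelogram meets only $O(1)$ cells of slope $a$. So the last expression is $\lesssim(R/h)\sum_Sw(S)^2$, the sum being over the cells of slope $a$.

Now sum over the cells of all slopes. Then $\sum_Sw(S)$ is the left side of \eqref{first}. Applying \eqref{cube} in each rescaled square $Q$, to the admissible measure obtained from $d^{-2\delta}\nu|_Q$, we get
$$\sum_Sw(S)^3\lessapprox d^{4\delta}R^{2\delta}\|\nu\|=(h^2/R)^{2\delta}\|\nu\|.$$
By the Cauchy--Schwarz inequality,
$$\frac Rh\sum_Sw(S)^2\lessapprox h^{-\e}\,\frac Rh\Big(\frac rR\Big)^{1-\delta}r^{\delta/3}\,n^{1/3}\Big(\frac{h^2}R\Big)^\delta\|\nu\|^{2/3}.$$
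The powers of $R$ cancel, and the lemma follows.
\end{proof}

\begin{propo}\label{high}
If $\delta>\frac12$, then
$$\int_{-1}^1\int|X_h^\phi f(a,\pi_a(p))|^2\,d\nu(p)\,da\lessapprox h^{2\delta-1}\|\nu\|.$$
\end{propo}

\begin{proof}
Let $\phi_0$ be even, with $\widehat{\phi_0}\in C_0^\infty(\R)$ equal to $1$ on a large interval about $0$. The function $b\mapsto|X_h^\phi f(a,b)|^2$ has spectrum in $[-C/h,C/h]$. So our integral equals $\int_{-1}^1\int_\R|X_h^\phi f|^2\,X_h^{\phi_0}1\,db\,da$. The region $|b|\geq4$ contributes $O(h\|\nu\|)$ and may be dropped. With $\widehat{\phi_1}(\eta)=\widehat{\phi_0}(\eta)-\widehat{\phi_0}(2\eta)$ we have $\phi_1\in\mathcal S_0$ and
$$X_h^{\phi_0}1=X_1^{\phi_0}1+\sum_{h\leq r<1,\ r\text{ dyadic}}X_r^{\phi_1}1.$$

Wherever a term on the right is $O(\|\nu\|)$, its contribution is acceptable by Lemma \ref{core} with $r=1$. This covers the first term. Now fix $r$ and a dyadic $\lambda$ with $\|\nu\|\lesssim\lambda\lesssim\|\nu\|/r$. Let $E$ be the union of the $n$ dyadic $r$-squares on which $\sup|X_r^{\phi_1}1|\in[\lambda,2\lambda)$. Every function $(r\partial_a)^j(r\partial_b)^kX_r^{\phi_1}1$ has the form $X_r^{\phi'}(x^j)$ with $\phi'\in\mathcal S_0$. Sobolev's inequality on each square, followed by Lemma \ref{core} with $h=r$, gives
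$$n\lambda^2r^2\lessapprox r^{4\delta/3}n^{1/3}\|\nu\|^{2/3},\quad\text{that is,}\quad\lambda n^{1/3}\lessapprox r^{2\delta/3-1}\|\nu\|^{1/3}.$$
A second use of Lemma \ref{core} yields $\lambda\int_E|X_h^\phi f|^2\lessapprox h^{2\delta-1}\|\nu\|$. There are $O(\log^2(2/h))$ pairs $(r,\lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{triples}]
Triples of diameter $O(h^{1/2})$ have measure $O(h^{2\delta})$. For the others, use a smooth Whitney partition of unity off the diagonal $\{p_1=p_2=p_3\}$. Each of its functions $\chi$ is supported in a product $Q_1\times Q_2\times Q_3$ of squares of side $cd$, on which the diameter is $\asymp d$. Here $c$ is a small constant and $d\gtrsim h^{1/2}$ is dyadic. For fixed $d$ the sets $Q=Q_1\cup Q_2\cup Q_3$ have bounded overlap. So it suffices to bound the contribution of $\chi$ by $\lessapprox h^{2\delta}\nu(Q)$.

In any triangle, the two sides adjacent to some vertex are at least half the diameter. So we may assume that $Q_1$ is at distance $\asymp d$ from both $Q_2$ and $Q_3$. Apply a similarity of ratio $\asymp1/d$ that maps $Q$ into $[-1,1]^2$ and puts the centers of $Q_1$ and $Q_2$ on a horizontal line. Multiply $\nu|_Q$ by $\asymp d^{-2\delta}$ to make its image admissible. Then $h$ is replaced by a dyadic number $\asymp h/d^2$, and the derivatives of $\chi$ and $W$ are uniformly bounded. Since $d^{6\delta}(h/d^2)^{2\delta}d^{-2\delta}=h^{2\delta}$, our task in the new coordinates is to prove
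\begin{equation}\label{local}
\Big|\int\chi\,\psi(W\Delta/h)\,d\nu^3\Big|\lessapprox h^{2\delta}\|\nu\|.
\end{equation}

If the line joining the centers of $Q_1$ and $Q_3$ has slope larger than $\frac14$ in absolute value, then $|\Delta|\gtrsim1$ and \eqref{local} is immediate. Otherwise put $u_j=x_j-x_1$ and $a_j=a(p_1,p_j)$ for $j=2,3$, where $p_j=(x_j,y_j)$. On the support of $\chi$ we have
$$|u_j|\asymp1,\qquad|a_j|\leq\tfrac12,\qquad\Delta=u_2u_3(a_3-a_2).$$

Suppose $\delta\leq\frac12$. The integrand is $O((1+|a_3-a_2|/h)^{-2})$. For fixed $p_1$, sort $a_2$ and $a_3$ into dyadic intervals of length $h$ and apply Schur's test. This bounds \eqref{local} by the sum of the quantities $\mathcal E(h)$ for the pairs $(Q_1,Q_2)$ and $(Q_1,Q_3)$. Proposition \ref{low} then applies.

Suppose $\delta>\frac12$. Choose $\phi\in\mathcal S_0$ with $\widehat\phi=1$ on a large enough annulus. With $W'=Wu_2u_3$,
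$$\psi(W\Delta/h)=\frac1h\int_\R\psi\Big(\frac{W'(a_3-a)}h\Big)\phi\Big(\frac{a-a_2}h\Big)\,da,$$
and the range $|a|>1$ contributes $O(h^2)$. Put
$$v_j=\frac{\pi_a(p_1)-\pi_a(p_j)}h=\frac{u_j(a-a_j)}h.$$
After multiplication by $\chi$, the integrand becomes $\chi\,\psi(-W'v_3/u_3)\,\phi(v_2/u_2)$. Its Fourier transform in $(v_2,v_3)$ is a smooth function of $(p_1,p_2,p_3,\eta_2,\eta_3)$, with compact support away from $\eta_2\eta_3=0$. Expand this function in a Fourier series in all the variables, and multiply by fixed cutoffs in $\eta_2,\eta_3$. The integrand becomes a sum, with rapidly decreasing coefficients, of terms
$$f_1(p_1)f_2(p_2)f_3(p_3)\,\phi_2(v_2)\phi_3(v_3).$$
Here $|f_j|\leq1$, and the $\phi_j\in\mathcal S_0$ have a fixed Fourier support and polynomially growing seminorms. Such a term contributes at most
$$h\int_{-1}^1\int|X_h^{\phi_2}f_2(a,\pi_a(p_1))|\,|X_h^{\phi_3}f_3(a,\pi_a(p_1))|\,d\nu(p_1)\,da.$$
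By the Cauchy--Schwarz inequality and Proposition \ref{high}, this is $\lessapprox h^{2\delta}\|\nu\|$.
\end{proof}

\section{From averages to a fixed frequency}

We now prove Proposition \ref{fixed}. The plan is to factor $B_t$ into block diagonal matrices whose blocks oscillate at much lower frequencies. Proposition \ref{sixth} is then used twice: to show that few frequencies give a block of large norm, and to show that the frequencies which occur are well distributed.

\subsection*{Factorization}
Fix a large integer $n$, on which all constants may depend, and put $\rho=h^{1/n}$. Let $\U=\{\alpha:\rho/C_0\leq\ell_\alpha\leq C_0\rho\}$, so that $\#\U\lesssim\rho^{-\delta}$. Cutting off $n-1$ suffixes in $\W(\rho)$ one after the other, we write each word of $\W(h)$ as a reduced product of $n$ elements of $\U$, provided $C_0$ is large.

For a reduced product $v_n\cdots v_1w_1\cdots w_n$ of elements of $\U$, put
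$$x_k=(w_1\cdots w_k)^+,\qquad y_l=(v_l\cdots v_1)^-,\qquad\Phi(x,y)=-2\log|x-y|.$$
Then $B_t$ is a submatrix of the matrix with rows $(w_1,\dots,w_n)$ and columns $(v_n,\dots,v_1)$ whose entry is $h^\delta e^{it\Phi(x_n,y_n)}$ if the product is reduced, and $0$ otherwise.

From now on $k+l=n$, and we set $\Phi(\cdot,y_0)=0$. We have
$$\Phi(x_n,y_n)=\sum_{l=1}^n\big(\Phi(x_n,y_l)-\Phi(x_n,y_{l-1})\big).$$
For $l\geq2$, replace $x_n$ by $x_{k+1}$ in the $l$-th term. The error is $(x_n-x_{k+1})(y_l-y_{l-1})$ times an average of $\partial_x\partial_y\Phi$. By \eqref{quasi}, the two differences are $O(\rho^{k+1})$ and $O(\rho^{l-1})$. Since $t\rho^n\asymp1$, the replacement multiplies the matrix by a smooth factor of modulus one in the variables $(y_l,y_{l-1},(y_l-y_{l-1})/\rho^{l-1})$. By Lemma \ref{schur},
$$\|B_t\|_{7/2}\lesssim\|U_{n-1}\cdots U_0\|_{7/2}.$$
Here $U_k$ maps functions of reduced tuples $(v_l,\dots,v_1,w_1,\dots,w_k)$ to functions of reduced tuples $(v_{l-1},\dots,v_1,w_1,\dots,w_{k+1})$. Its entry is
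$$\rho^\delta\exp\big(it(\Phi(x_{k+1},y_l)-\Phi(x_{k+1},y_{l-1}))\big)$$
when the $n-1$ common letters agree, and $0$ otherwise. So $U_k$ is block diagonal, with blocks indexed by the common letters. Let $\N_k=O(1)$ be the operator norm of a block, regarded as a function of these letters.

For $1\leq k\leq n-2$, multiply each block of $U_k$ by $\N_k^{z-1}$. The product of all the $U_k$ becomes a holomorphic family of matrices, equal to the original one at $z=1$. On $\Re z=0$ its operator norm is $O(1)$. Each of its entries comes from a single term of the matrix product, so on $\Re z=7/4$ the square of its Hilbert--Schmidt norm is
$$\Sigma:=\rho^{2n\delta}\sum_{v_n\to\dots\to w_n}\ \prod_{k=1}^{n-2}\N_k^{3/2}.$$
Complex interpolation of Schatten norms \cite{Si} gives
\begin{equation}\label{interp}
\|B_t\|_{7/2}\lesssim\Sigma^{2/7}.
\end{equation}

\subsection*{The blocks}
For $1\leq k\leq n-2$, put
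$$g_k=v_{l-1}\cdots v_1w_1\cdots w_k,\qquad a_k=v_{l-1},\qquad b_k=w_k,\qquad S_k=\log(\rho\,t\,\ell_{g_k}).$$
Then $S_k=O(1)$. The corresponding block has columns $v\to a_k$ and rows $w$ with $b_k\to w$. By \eqref{mob}, up to diagonal unitary matrices on both sides, its entries are $\rho^\delta\ell_{vg_kw}^{it}$. Again by \eqref{mob}, and up to such matrices, they are
$$\rho^\delta\Big(1+\frac{\ell_{g_k}}{(v^--g_k^+)(w^+-g_k^-)}\Big)^{-2it}.$$

For $a,b\in\U$ and $S\in\R$, let $\N(a,b,S)$ be the operator norm of the matrix
$$\rho^\delta\Big(\exp\frac{-2ie^S/\rho}{(v^--a^+)(w^+-b^-)}\Big)_{b\to w,\ v\to a},\qquad v,w\in\U.$$
We have $t\ell_{g_k}^2\lesssim1$, $g_k^+=a_k^++O(\rho)$ and $g_k^-=b_k^-+O(\rho)$. So for $(a,b)=(a_k,b_k)$ and $|S-S_k|\leq\rho$, the last two matrices differ by a smooth factor in $v^-$. Hence
\begin{equation}\label{block}
\N_k\lesssim\N(a_k,b_k,S)\qquad\text{whenever }|S-S_k|\leq\rho.
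\end{equation}

The families $1/(v^--a^+)$ and $1/(w^+-b^-)$ are bounded and $\rho$-regular, uniformly in $a$ and $b$, by Lemma \ref{count}. Proposition \ref{sixth} for the phase $xy$ therefore gives $\int_{|S|\leq C}\N(a,b,S)^6\,dS\lessapprox\rho^{2\delta}$. Equip $\Omega=\U\times\U\times\R$ with $\rho^{2\delta}$ times the product of counting measure and $dS$. Let $F=\N^{3/2}\one_{|S|\leq C}$, with $C$ large. Then
\begin{equation}\label{F}
\|F\|_{L^{8/5}(\Omega)}\lesssim\|F\|_{L^4(\Omega)}\lessapprox\rho^{\delta/2}.
\end{equation}

\subsection*{Distribution of the frequencies}
For $k\leq n-3$ we have $g_kb_{k+1}=a_kg_{k+1}$. Computing $\ell$ on both sides with \eqref{mob} and \eqref{quasi}, we obtain
$$S_{k+1}-S_k=\lambda(a_k,b_k;a_{k+1},b_{k+1})+O(\rho),$$
where
$$\lambda(a,b;a',b')=\log\frac{\ell_{b'}\,|a'^+-a^-|^2}{\ell_a\,|b'^+-b^-|^2}.$$
Let $\chi\geq0$ be an even Schwartz function that is at least $1$ on a large interval about $0$ and has a compactly supported Fourier transform. Let $P$ be the operator on $\Omega$ with kernel
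$$P(a,b,S;a',b',S')=\one_{a\to a'}\one_{b\to b'}\,\frac1\rho\,\chi\Big(\frac{S'-S-\lambda(a,b;a',b')}\rho\Big).$$

In $\Sigma$, sum first over $v_n,v_{n-1},w_{n-1},w_n$, on which the product does not depend. The remaining letters are exactly the $a_k$ and $b_k$. Average \eqref{block} over $S\in[S_k-\rho,S_k+\rho]$, separately for each $k$. This gives
\begin{equation}\label{chain}
\begin{aligned}
\Sigma&\lesssim\frac1\rho\int_{\Omega^{n-2}}\prod_{k=1}^{n-2}F(\omega_k)\prod_{k=1}^{n-3}P(\omega_k;\omega_{k+1})\\
&\lesssim\frac1\rho\,\|F\|_{L^4}^{n-2}\,\|P\|_{L^{8/5}\to L^{8/3}}^{n-3}.
\end{aligned}
\end{equation}
The second step is H\"older's inequality, with $\frac14+\frac38=\frac58$.

Under the Fourier transform in $S$, the operator $P$ becomes multiplication by $\widehat\chi(\rho\xi)P_\xi$, where $P_\xi$ is the matrix $\rho^{2\delta}(\one_{a\to a'}\one_{b\to b'}e^{i\xi\lambda})$. Up to diagonal unitary matrices, $P_\xi$ is the tensor product of
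$$\rho^\delta\big(\one_{b\to b'}|b'^+-b^-|^{-2i\xi}\big)_{b,b'\in\U}$$
with its complex conjugate. Let $\mathfrak n(\xi)$ be the operator norm of this last matrix. Then $\rho^\delta\leq\mathfrak n(\xi)\lesssim1$ and $\|P_\xi\|=\mathfrak n(\xi)^2$. Proposition \ref{sixth} for the logarithmic phase, summed over dyadic ranges, gives
$$\int_{|\xi|\leq C/\rho}\mathfrak n(\xi)^6\,d\xi\lessapprox\rho^{-(1-2\delta)_+}.$$

Consider the operators with multipliers $\widehat\chi(\rho\xi)\,\mathfrak n(\xi)^{8z-2}P_\xi$. On $\Re z=0$ they are uniformly bounded on $L^2(\Omega)$. On $\Re z=1$ their kernels, and hence their norms from $L^1$ to $L^\infty$, are bounded by a constant times the integral above. Stein's interpolation theorem at $z=\frac14$ yields
$$\|P\|_{L^{8/5}\to L^{8/3}}\lessapprox\rho^{-(1-2\delta)_+/4}.$$
Inserting this and \eqref{F} into \eqref{chain}, we find
$$\Sigma\lessapprox\rho^{-2}\,h^{\delta/2-(1-2\delta)_+/4}=h^{\frac72(\delta-\sigma_*)-2/n}.$$
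Since $n$ is arbitrary, \eqref{interp} proves Proposition \ref{fixed}. \qed

\end{document}
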